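\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[breaklinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fct}[thm]{Fact}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{qst}[thm]{Question}

\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{\textnormal{(\theenumi)}}

\newcommand{\NTP}{\mathrm{NTP}_2}
\newcommand{\TP}{\mathrm{TP}_2}
\newcommand{\M}{\mathbb{M}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\cf}{cf}

\begin{document}

\title{Uniform local character in NTP$_2$ theories}
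\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that dividing in an $\NTP$ theory has uniform local character over finite sets: given $\varphi$ and $k$, every finite consistent set of instances of $\varphi$ has boundedly many parameters over which none of its members $k$-divides. This property characterizes $\NTP$. It was conjectured by Chernikov and Jiang as the analogue of uniform definability of types over finite sets.

We deduce a Sauer--Shelah lemma for $\NTP$ theories, which is their second conjecture, and a characterization of $\NTP$ by local character in elementary extensions of pairs.

The proof goes through an $\eps$-net theorem and a $(p,q)$-theorem for dividing. Its first step shows that $\NTP$ implies resilience, as asked by Ben Yaacov and Chernikov.
\end{abstract}

\maketitle

\section*{Introduction}

The simple theories of Shelah \cite{She80} are those in which dividing has local character: every complete type has a small subset of its domain over which it does not divide. This fails already in dense linear orders. NIP theories nevertheless retain a finite form of it. By uniform definability of types over finite sets \cite{CS15,EK21}, a $\varphi$-type over a finite set is defined, in a uniform way, using boundedly many of its parameters. This strengthens the Sauer--Shelah lemma \cite{Sau72,She72}, which bounds the number of such types by a polynomial.

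Both classes are contained in $\NTP$, where a good part of the theory of forking survives. Forking equals dividing over extension bases \cite{CK12}, and Ben Yaacov and Chernikov \cite{BC14} proved the chain condition and an independence theorem there. Chernikov and Jiang \cite{CJ26} recently proposed a counterpart of local character for this class, \emph{uniform local character over finite sets} (ULCFS). They also introduced a function counting pairwise inconsistent partial $\varphi$-types of a fixed size over a finite set.

\begin{conj}[\cite{CJ26}]\label{conj}
Every $\NTP$ theory has ULCFS, and its counting functions are bounded by polynomials whose degree does not depend on the size of the types.
\end{conj}

They proved this for simple and for NIP theories, and showed that the first assertion implies the second. For a general $\NTP$ theory they obtained a power saving over the trivial bound. We prove both assertions, in the following form.

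\begin{thm}\label{thm:main}
The following are equivalent for a complete theory $T$.
\begin{enumerate}
\item $T$ is $\NTP$.
\item For every $\varphi(x,y)$ and $k$ there is $d$ such that, whenever $B$ is finite and $\{\varphi(x,b)\}_{b\in B}$ is consistent, there is $B_0\subseteq B$ of size at most $d$ over which no $\varphi(x,b)$ with $b\in B$ $k$-divides.
\item For every $\varphi(x,y)$ and $m$ there is $d$ such that, for every fixed $h$, a family of pairwise $m$-incompatible positive $\varphi$-types of size at most $h$ over $l$ parameters has $O(l^d)$ members (Definition~\ref{dfn:count}).
\item For every $M\vDash T$, $A\subseteq M$ and finite tuple $c$ from $M$, there are an elementary extension $(M',A')$ of the pair $(M,A)$ and $C\subseteq A'$ with $|C|\leq|T|$ such that $\tp(c/A')$ does not divide over $C$.
\item $T$ is resilient.
\end{enumerate}
\end{thm}

If one does not allow the extension in (iv), the condition becomes the definition of simplicity. So an $\NTP$ theory fails to be simple only because the base of a type may be missing from its domain.

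Section~\ref{sec:sub} contains the basic construction of a $\TP$ array. We show that the consistency of a fixed set of formulas with the terms of an indiscernible sequence cannot alternate forever between a strong form of consistency and outright inconsistency.

In Section~\ref{sec:res} we use this to prove that $\NTP$ theories are resilient. This answers \cite[Question 4.14]{BC14}, which is listed as open in \cite{CJ26}.

Sections~\ref{sec:net} and~\ref{sec:ulc} are the passage from indiscernible sequences to arbitrary finite sets. We prove an $\eps$-net theorem and a $(p,q)$-theorem for all $\NTP$ theories, in which ``has a point in $N$'' is replaced by ``does not $k$-divide over $N$''. Some replacement is necessary, since the usual $(p,q)$-theorem for all formulas implies NIP \cite{CJ26}. Item (ii) is a special case of our $(p,q)$-theorem.

The last section derives (iii) and (iv) and completes the proof of Theorem~\ref{thm:main}. It also answers a question of Kaplan and Simon \cite{KS17} on types over models of singular cardinality.

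\subsection*{Preliminaries}

We work in a monster model $\M$ of a complete theory $T$. Tuples are finite unless we say otherwise, and $I+J$ is the concatenation of the sequences $I$ and $J$. An indexed family of formulas is \emph{$k$-inconsistent} (where $k\geq2$) if any $k$ members with distinct indices are inconsistent. A formula $\varphi(x,b)$ \emph{$k$-divides} over $C$ if there is a $C$-indiscernible sequence $(b_j)_{j<\omega}$ with $b_0=b$ such that $\{\varphi(x,b_j)\}_{j<\omega}$ is $k$-inconsistent.

A \emph{path} in an array $(a_{tj})$ is a sequence $(a_{t\eta(t)})_t$ with one entry from each row. The array is \emph{strongly indiscernible} if its rows are mutually indiscernible and form an indiscernible sequence.

\begin{dfn}
The formula $\varphi(x,y)$ has $\TP$ if for some $k$ there is an array $(a_{tj})_{t,j<\omega}$ on which $\varphi$ is $k$-inconsistent along each row and consistent along each path. The theory $T$ is $\NTP$ if no formula has $\TP$.
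\end{dfn}

Naming parameters preserves $\NTP$. We use the following standard consequences of Ramsey's theorem and compactness (see \cite{Che14} for the last two).

\begin{fct}\label{fct:basic}
\begin{enumerate}
\item For fixed $\varphi$ and $k$, the set of pairs $(b,e)$ such that $\varphi(x,b)$ $k$-divides over $e$ is type-definable over $\emptyset$. Moreover, $\varphi(x,b)$ $k$-divides over $C$ if and only if it $k$-divides over every finite subset of $C$.
\item Suppose that a partial type holds of every array obtained from a given $\omega\times\omega$ array by choosing a subsequence of the rows and then a subsequence of each row. Then it holds of some strongly indiscernible array.
\item If $T$ has $\TP$, then some formula has $\TP$ with $k=2$, witnessed by a strongly indiscernible array.
\end{enumerate}
\end{fct}

\section{Subordinate tuples}\label{sec:sub}

We will recognize $\TP$ by colouring an indiscernible sequence. A criterion of this kind is used in \cite[Section 4]{KS17}.

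\begin{lem}\label{lem:colour}
Let $(a_l)_{l<\omega}$ be indiscernible, $\theta(y,z)$ a formula and $k\geq2$. Suppose that for all $L,m<\omega$ and $f\colon L\to m$ there are $(e_l)_{l<L}\equiv(a_l)_{l<L}$ and $(d_j)_{j<m}$ such that $\{\theta(y,d_j)\}_{j<m}$ is $k$-inconsistent and $\vDash\theta(e_l,d_{f(l)})$ for all $l<L$. Then $\theta$ has $\TP$.
\end{lem}

\begin{proof}
Fix $n,m$ and enumerate the functions $n\to m$ as $(\eta_l)_{l<L}$. For each $t<n$ apply the hypothesis to $f(l)=\eta_l(t)$, and move $(e_l)$ to $(a_l)$ by an automorphism. This gives a $k$-inconsistent row $(d_{tj})_{j<m}$ with $\vDash\theta(a_l,d_{t\eta_l(t)})$ for all $l$. Thus $a_l$ realizes the path $\eta_l$, and compactness finishes the proof.
\end{proof}

Fix the Ehrenfeucht--Mostowski type $q$ of an infinite indiscernible sequence of $y$-tuples. A \emph{$q$-sequence} is a sequence, finite or infinite, all of whose finite subsequences have the type prescribed by $q$.

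\begin{dfn}
\begin{enumerate}
\item Let $\bar u$ be a finite $q$-sequence. A formula $\varphi(x,y,\bar u)$ is \emph{persistent} if $\{\varphi(x,v,\bar u)\}_{v\in V}$ is consistent whenever $V+\bar u$ is a $q$-sequence. By compactness it suffices to check this for one infinite $V$.
\item Let $K$ be a $q$-sequence and $Y$ a finite tuple of $y$-tuples. We say that $Y$ is \emph{subordinate} to $K$ if $\{\varphi(x,b,\bar u)\}_{b\in Y}$ is consistent for every finite subsequence $\bar u$ of $K$ and every persistent $\varphi(x,y,\bar u)$, with $x$ of any length.
\end{enumerate}
\end{dfn}

Subordination is a type-definable condition on $(Y,K)$, and it holds if and only if it holds for all finite subsequences of $K$. For example, if $Y+K$ is a $q$-sequence, then $Y$ is subordinate to $K$.

\begin{lem}\label{lem:move}
Let $Y$ be subordinate to $K$, and let $V+K$ be a $q$-sequence with $V$ infinite. If $\vDash\varphi(c,v)$ for all $v\in V$, then there is $c'\equiv_Kc$ such that $\vDash\varphi(c',b)$ for all $b\in Y$.
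\end{lem}

\begin{proof}
For each $\psi(x,\bar u)\in\tp(c/K)$ the formula $\varphi(x,y)\wedge\psi(x,\bar u)$ is persistent, as witnessed by $c$ and $V$. Apply subordination and compactness.
\end{proof}

\begin{prp}\label{prp:gap}
Assume that $T$ is $\NTP$. Let $(a_0,b_0,a_1,b_1,\dots)+\bar u$ be a $q$-sequence with $\bar u$ finite, and let $Y$ be subordinate to $(a_i)_{i<\omega}+\bar u$. If $\varphi(x,y,\bar u)$ is persistent, then for some $i$ the set $\{\varphi(x,b,\bar u)\}_{b\in Y+b_i}$ is consistent.
\end{prp}

\begin{proof}
Name $\bar u$ by constants and replace $q$ by the type over $\bar u$ of $(a_i)_{i<\omega}$. The hypotheses are preserved, so we may assume that $\bar u$ is empty. For a tuple $Z$ of the same length as $Y$, put
\[
E(y,Z):=\neg\exists x\Bigl(\varphi(x,y)\wedge\bigwedge_{b\in Z}\varphi(x,b)\Bigr),
\qquad
\theta(y;c,Z):=\varphi(c,y)\wedge E(y,Z).
\]
Suppose that $\vDash E(b_i,Y)$ for all $i$. We show that $\theta$ has $\TP$.

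Fix $f\colon L\to m$ and let $P_j=\{l<L:f(l)\geq j\}$. By downward induction on $j\leq m$ we construct a $q$-sequence $V_j+(e_l)_{l\in P_j}$, with $V_j$ of order type $\Q$, and pairs $(c_t,Y_t)$ for $j\leq t<m$, such that:
\begin{itemize}
\item[(a)] $\vDash\theta(e_l;c_{f(l)},Y_{f(l)})$ for $l\in P_j$;
\item[(b)] $\vDash\varphi(c_t,v)$ for $v\in V_j$ and $j\leq t<m$;
\item[(c)] $\vDash\varphi(c_{t'},b)$ for $b\in Y_t$ and $j\leq t<t'<m$.
\end{itemize}
For $j=m$ any $V_m$ will do. Suppose that stage $j+1$ is complete. Write $V_{j+1}=V+V_j$ with both parts of order type $\Q$, and let $K=V_j+(e_l)_{l\in P_{j+1}}$.

First we find $Y_j$ and the tuples $e_l$ with $f(l)=j$ so that:
\begin{itemize}
\item $V_j+(e_l)_{l\in P_j}$ is a $q$-sequence;
\item $\vDash E(e_l,Y_j)$ whenever $f(l)=j$;
\item $Y_j$ is subordinate to $K$.
\end{itemize}
These conditions form a partial type over $K$, and a finite part of it mentions a finite subsequence $K_0$ of $K$. List $K_0$ and the new indices $l$ in their intended order. Embed this finite order into $(a_0,b_0,a_1,b_1,\dots)$, sending $K_0$ to terms $a_i$ and the new indices to terms $b_i$. The image of $K_0$ has the same type as $K_0$. An automorphism taking it to $K_0$ takes $Y$ and the chosen terms $b_i$ to a solution of the finite part. So the partial type is consistent.

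Next let $\bar c=(c_t)_{j<t<m}$. By (b), $\bar c$ satisfies $\bigwedge_t\varphi(x_t,v)$ for all $v\in V$. Lemma~\ref{lem:move} gives $\bar c'\equiv_K\bar c$ satisfying $\bigwedge_t\varphi(x_t,b)$ for all $b\in Y_j$. Move $Y_j$ and the new tuples $e_l$ by an automorphism over $K$ taking $\bar c'$ to $\bar c$. The three conditions above still hold, and now so does (c).

Finally, since $\varphi$ is persistent, we can choose $c_j$ satisfying $\varphi(x,v)$ for every term $v$ of $V_j+(e_l)_{l\in P_j}$. This gives (a) and (b), and completes the induction.

If $t<t'$, then $\theta(y;c_t,Y_t)\wedge\theta(y;c_{t'},Y_{t'})$ is inconsistent. Indeed, for a realization $e$ we would have $\vDash\varphi(c_{t'},e)$, so by (c) the tuple $c_{t'}$ would contradict $E(e,Y_t)$. As $(e_l)_{l<L}$ is a $q$-sequence, Lemma~\ref{lem:colour} applies with $k=2$.
\end{proof}

\begin{rmk}
A formula of the same shape as $\theta$, combining an instance of $\varphi$ with an inconsistency statement, appears in Chernikov's proof that $\mathrm{SOP}_2$ implies $\mathrm{SOP}_3$ \cite{Che26}. Here subordination lets us interleave the realizations of its instances in an arbitrary pattern, which is what $\TP$ requires.
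\end{rmk}

\section{Resilience}\label{sec:res}

We use the following form of the definition; see \cite[Remark 4.9 and Lemma 4.10]{BC14}.

\begin{dfn}
The theory $T$ is \emph{resilient} if for every indiscernible sequence $(a_i)_{i\in\Q}$, whenever $\varphi(x,a_0)$ divides over $a_{\neq0}$, the set $\{\varphi(x,a_i)\}_{i\in\Q}$ is inconsistent.
\end{dfn}

A formula mentions finitely many variables, so it makes no difference if the $a_i$ are allowed to be infinite tuples.

\begin{thm}\label{thm:res}
Every $\NTP$ theory is resilient.
\end{thm}

\begin{proof}
Suppose that $\{\varphi(x,a_i)\}_{i\in\Q}$ is consistent and $\varphi(x,a_0)$ $k$-divides over $a_{\neq0}$. Let $q$ be the Ehrenfeucht--Mostowski type of $(a_i)$, so that $\varphi$ is persistent. Call $(b_j)_{j<\omega}$ a \emph{row} if $\{\varphi(x,b_j)\}_{j<\omega}$ is $k$-inconsistent. By compactness:
\begin{itemize}
\item[$(*)$] for every $q$-sequence $J+J'$ there is a row $(b_j)_{j<\omega}$ such that each $J+b_j+J'$ is a $q$-sequence.
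\end{itemize}
We show by induction on $N$ that there are $N$ rows and an infinite $q$-sequence to which all paths through these rows are subordinate. Then $\varphi$ is consistent along every path, so it has $\TP$.

The case $N=0$ is trivial. Suppose that we have $N$ rows, and let $\lambda=|T|^+$. By compactness we may take the $q$-sequence to be $(w_\alpha)_{\alpha<\lambda}+K$, with $K$ of order type $\omega$. It is enough to find a row such that $Y+b$ is subordinate to $K$ for every old path $Y$ and every $b$ in the new row. Suppose that there is none.

For $\alpha<\lambda$ in turn we insert a tuple $b_\alpha$ immediately after $w_\alpha$, so that the whole sequence remains a $q$-sequence. At stage $\alpha$, apply $(*)$ to the sequence built so far and the cut after $w_\alpha$. By our supposition, the resulting row has a member $b_\alpha$ such that $Y_\alpha+b_\alpha$ is not subordinate to $K$, for some old path $Y_\alpha$. Let this be witnessed by a persistent formula $\psi_\alpha(x_\alpha,y,\bar u_\alpha)$, with $\bar u_\alpha$ from $K$.

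There are at most $|T|$ possibilities for $(Y_\alpha,\psi_\alpha,\bar u_\alpha)$. So this triple takes the same value $(Y,\psi,\bar u)$ on some $\alpha_0<\alpha_1<\cdots$. Now $Y$, $\psi$ and the $q$-sequence $(w_{\alpha_0},b_{\alpha_0},w_{\alpha_1},b_{\alpha_1},\dots)+\bar u$ contradict Proposition~\ref{prp:gap}.
\end{proof}

\begin{rmk}
The converse is \cite[Proposition 4.11]{BC14}. The other two parts of \cite[Question 4.14]{BC14} now also have positive answers. Resilience passes to reducts because $\NTP$ does, and in an $\NTP$ theory type-definability of dividing implies lowness, by \cite[Proposition 4.13]{BC14}.
\end{rmk}

We will need the following consequence. That it follows from resilience is contained in \cite[Proposition 4.5 and Lemma 4.10]{BC14}; we include the argument because we use it for infinite tuples.

\begin{lem}\label{lem:cross}
Assume that $T$ is $\NTP$. Let $(a_i)_{i\in\Q}$ be an indiscernible sequence of possibly infinite tuples, and let $\bar b=(b_j)_{j<\omega}$ be indiscernible over $a_{\neq0}$ with $b_0=a_0$. Then there is an $\omega\times\omega$ array whose rows have the type of $\bar b$ and whose paths have the type of $(a_i)_{i<\omega}$.
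\end{lem}

\begin{proof}
Let $q$ be the Ehrenfeucht--Mostowski type of $(a_i)$. By induction on $N$ we find an array $P$ with $N$ rows of the type of $\bar b$, and a $q$-sequence $K$ of order type $\Q$, such that $Y+K$ is a $q$-sequence for each path $Y$ of $P$. This suffices by compactness.

Given $P$ and $K$, we may assume by Ramsey's theorem that $K$ is indiscernible over $P$, and then by an automorphism that $K=(a_i)_{i\in\Q}$. Let $K'=(a_i)_{i>1}$ and $r(z,y)=\tp(Pa_0/K')$. The sequence $(a_i)_{i<1}$ is indiscernible over $K'$, and $P$ realizes $\bigcup_{i<1}r(z,a_i)$. By Theorem~\ref{thm:res}, with $K'$ named, no formula in $r(z,a_0)$ divides over $a_{\neq0}$. Hence $\bigcup_jr(z,b_j)$ has a realization $P'$. Then $P'b_j\equiv_{K'}Pa_0$ for all $j$, so $P'$ with the additional row $\bar b$ works together with $K'$.
\end{proof}

\section{$\eps$-nets}\label{sec:net}

Non-dividing is an open condition, and we keep track of the formulas that witness it.

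\begin{dfn}
A formula $\delta(y,w)$ over $\emptyset$ is a \emph{$k$-certificate} for $\varphi(x,y)$ if $\vDash\delta(b,e)$ implies that $\varphi(x,b)$ does not $k$-divide over $e$.
\end{dfn}

Certificates are closed under finite disjunctions and under adding dummy variables to $w$. By Fact~\ref{fct:basic}(i), $\varphi(x,b)$ $k$-divides over $e$ if and only if $(b,e)$ satisfies no $k$-certificate.

\begin{lem}\label{lem:cert}
Let $\delta(y,w)$ be a $k$-certificate for $\varphi(x,y)$. There is $s\geq k$ with the following properties.
\begin{enumerate}
\item If $\vDash\delta(b_j,e)$ for all $j<s$, then $\{\varphi(x,b_j)\}_{j<s}$ is not $k$-inconsistent.
\item If $\varphi(x,b)$ $k$-divides over $C$, then $\delta(b,w)$, as a formula in $w$, $s$-divides over $C$.
\end{enumerate}
\end{lem}

\begin{proof}
If (i) fails for every $s$, then compactness and Ramsey's theorem give $e$ and an $e$-indiscernible sequence $(b_j)_{j<\omega}$ satisfying $\delta(y,e)$, along which $\varphi$ is $k$-inconsistent. This contradicts the definition of a certificate. For (ii), note that by (i) a sequence witnessing that $\varphi(x,b)$ $k$-divides also witnesses that $\delta(b,w)$ $s$-divides.
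\end{proof}

Say that $(e_i)_{i<D}$ is \emph{$s$-shattered} by $\theta(w,y)$ if for every $S\subseteq D$ there is $b_S$ such that $\vDash\theta(e_i,b_S)$ for $i\in S$, and $\theta(w,b_S)$ $s$-divides over $(e_i)_{i\notin S}$. Kaplan and Simon excluded infinite shattered sets assuming both $\NTP$ and a form of resilience \cite[Corollary 4.7]{KS17}. With Theorem~\ref{thm:res} available, their argument needs only $\NTP$.

\begin{prp}\label{prp:dim}
Assume that $T$ is $\NTP$. For all $\theta(w,y)$ and $s$ there is $D\geq1$ such that no tuple of length $D$ is $s$-shattered by $\theta$.
\end{prp}

\begin{proof}
Suppose not. Being $s$-shattered is type-definable and passes to subtuples. So there is an indiscernible sequence $(e_{li})_{(l,i)\in\omega\times\Q}$, ordered lexicographically, whose finite subsequences are all $s$-shattered. The infinite tuples $A_i=(e_{li})_{l<\omega}$ form an indiscernible sequence $(A_i)_{i\in\Q}$. By compactness there is $b$ such that $\theta(w,b)$ holds of every term of $A_0$ and $s$-divides over $A_{\neq0}$. Hence there is a sequence $(B_jb_j)_{j<\omega}$, indiscernible over $A_{\neq0}$ and starting with $A_0b$, such that $\{\theta(w,b_j)\}_j$ is $s$-inconsistent.

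Apply Lemma~\ref{lem:cross} to $(A_i)$ and $(B_j)$, and extend each row of the resulting array to a copy of $(B_jb_j)_j$. We get an array $(B_{tj}b_{tj})_{t,j<\omega}$ such that:
\begin{itemize}
\item $\{\theta(w,b_{tj})\}_j$ is $s$-inconsistent for each $t$;
\item $\theta(w,b_{tj})$ holds of every term of $B_{tj}$;
\item every path of $(B_{tj})$ has the type of $(A_t)_{t<\omega}$.
\end{itemize}
By Fact~\ref{fct:basic}(ii) we may take the array strongly indiscernible. Then all paths of $(b_{tj})$ have the same type, so $\theta$ is inconsistent along them by $\NTP$. By indiscernibility, $\{\theta(w,b_{t0})\}_{t<\omega}$ is $N$-inconsistent for some $N$.

After an automorphism, $B_{t0}=A_t$ for all $t<\omega$. Thus $\vDash\theta(e_{lt},b_{t0})$ for all $l,t<\omega$. For every $f\colon L\to m$, the tuple $(e_{lf(l)})_{l<L}$ is an increasing subsequence of the original indiscernible sequence. So Lemma~\ref{lem:colour}, with $d_j=b_{j0}$, shows that $\theta$ has $\TP$, a contradiction.
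\end{proof}

\begin{thm}\label{thm:net}
Assume that $T$ is $\NTP$, and fix $\theta(w,y)$ and $s$. For every $0<\eps\leq1$ there are $m=O(\eps^{-1}\log(2/\eps))$ and an $s$-certificate $\zeta(y,w_0,\dots,w_{m-1})$ for $\theta$ with the following property. Every finitely supported probability measure $\nu$ on $w$-tuples has a tuple $\bar e=(e_0,\dots,e_{m-1})$ from its support such that, for all $b$,
\[
\nu(\theta(w,b))\geq\eps\quad\Longrightarrow\quad{}\vDash\zeta(b,\bar e).
\]
In particular, every instance of $\theta$ which $s$-divides over $\bar e$ has measure less than $\eps$.
\end{thm}

\begin{proof}
Let $D$ be as in Proposition~\ref{prp:dim}. By compactness there are $s$-certificates $\gamma_S(y,(w_i)_{i\in D\setminus S})$ for $\theta$, one for each $S\subseteq D$, such that
\begin{equation}\label{eq:noshatter}
\bigwedge_{S\subseteq D}\Bigl(\bigwedge_{i\in S}\theta(w_i,y_S)\wedge\neg\gamma_S\bigl(y_S,(w_i)_{i\in D\setminus S}\bigr)\Bigr)
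\quad\text{is inconsistent.}
\end{equation}
Let $t$ be the least positive integer with $2^t>9t/\eps$. Put $r=Dt$, $M=\lceil2r/\eps\rceil$ and $m=M-r$. Then $m\geq D$, the number $m$ has the stated order of magnitude, and $M\leq3r/\eps$. Therefore
\begin{equation}\label{eq:count}
\eps^r\binom Mr\geq\Bigl(\frac{\eps M}r\Bigr)^r\geq2^r>\Bigl(\frac{9t}\eps\Bigr)^D\geq\Bigl(\frac{3M}D\Bigr)^D\geq\sum_{i\leq D}\binom Mi.
\end{equation}
Let $\zeta$ be the disjunction of all formulas $\gamma_S(y,\bar w')$, where $S\subseteq D$ and $\bar w'$ is a subsequence of $(w_0,\dots,w_{m-1})$ of length $D-|S|$. This is an $s$-certificate.

Suppose that the conclusion fails for $\nu$. Then for every $m$-tuple $\bar e$ from the support we can choose $b(\bar e)$ with $\nu(\theta(w,b(\bar e)))\geq\eps$ and $\vDash\neg\zeta(b(\bar e),\bar e)$. Draw $e_0,\dots,e_{M-1}$ independently according to $\nu$. For $R\subseteq M$ of size $r$, let $b^R=b((e_i)_{i\notin R})$, and call $R$ \emph{good} if $\vDash\theta(e_i,b^R)$ for all $i\in R$. Conditioning on $(e_i)_{i\notin R}$, we see that $R$ is good with probability at least $\eps^r$. Fix an outcome with at least $\eps^r\binom Mr$ good sets.

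By \eqref{eq:count} and the Sauer--Shelah lemma, there is $J\subseteq M$ of size $D$ such that every $S\subseteq J$ equals $R\cap J$ for some good $R$. For this $R$ put $b_S=b^R$. Then $\vDash\theta(e_i,b_S)$ for $i\in S$. Also $J\setminus S$ is disjoint from $R$, so the failure of $\zeta$ gives $\vDash\neg\gamma_S(b_S,(e_i)_{i\in J\setminus S})$, where we identify $J$ with $D$ in increasing order. This contradicts \eqref{eq:noshatter}.
\end{proof}

\begin{rmk}
The proof adapts the double sampling argument of Haussler and Welzl \cite{HW87}, and gives the same order of magnitude for $m$. The formula $\theta$ may well have the independence property. What has finite VC-dimension is a partial concept class in the sense of \cite{AHHM21}: a concept labels $1$ some realizations of $\theta(w,b)$, labels $0$ a set over which $\theta(w,b)$ $s$-divides, and is undefined elsewhere.
\end{rmk}

\section{Uniform local character}\label{sec:ulc}

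Throughout this section $T$ is $\NTP$, and $\varphi(x,y)$ and $k$ are fixed. We call a set or tuple of parameters \emph{consistent} if the corresponding instances of $\varphi$ are jointly consistent.

\begin{lem}\label{lem:indep}
There are $n\geq2$ and a $k$-certificate $\delta(y,w)$ for $\varphi$, where $w$ is an $(n-1)$-tuple of $y$-tuples, such that for every consistent tuple $(b_i)_{i<n}$ we have $\vDash\delta(b_i,b_{\neq i})$ for some $i<n$.
\end{lem}

\begin{proof}
Consider the following condition on a finite tuple $(b_i)_{i<n}$: it is consistent, and each $\varphi(x,b_i)$ $k$-divides over $b_{\neq i}$. The condition is type-definable and passes to subtuples. If it held of arbitrarily long tuples, it would hold of all finite subsequences of an indiscernible sequence indexed by $\Q$, contrary to Theorem~\ref{thm:res}. So for some $n\geq2$ every consistent $n$-tuple has an index $i$ such that $(b_i,b_{\neq i})$ satisfies a $k$-certificate. By compactness finitely many certificates suffice. Let $\delta$ be their disjunction.
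\end{proof}

Fix such $n$ and $\delta$. They give a fractional Helly theorem in which consistency is weakened to non-dividing in the conclusion.

\begin{lem}\label{lem:helly}
Let $\mu$ be a probability measure on a finite set $B$ of parameters. If the consistent $n$-tuples have $\mu^n$-measure at least $\alpha$, then $\mu(\delta(y,e))\geq\alpha/n$ for some $e\in B^{n-1}$.
\end{lem}

\begin{proof}
The $n$ events $\delta(b_i,b_{\neq i})$ have the same probability and cover the consistent tuples. So each has probability at least $\alpha/n$. That probability is the average of $\mu(\delta(y,e))$ over $e$ drawn from $\mu^{n-1}$.
\end{proof}

A set $B$ of parameters has the \emph{$(p,n)$-property} if every $p$-tuple from $B$, possibly with repetitions, has a consistent subtuple of length $n$.

\begin{thm}\label{thm:pq}
For every $p\geq n$ there are $d$ and a $k$-certificate $\zeta(y,y_0,\dots,y_{d-1})$ for $\varphi$ such that, for every finite non-empty $B$ with the $(p,n)$-property, there is $\bar e\in B^d$ with $\vDash\zeta(b,\bar e)$ for all $b\in B$.
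\end{thm}

\begin{proof}
Let $s$ be given by Lemma~\ref{lem:cert} for $\delta$, and let $\eps=1/\bigl(n\binom pn\bigr)$. Apply Theorem~\ref{thm:net} to $\theta(w,y):=\delta(y,w)$, $s$ and $\eps$. We obtain $m$ and an $s$-certificate $\zeta$ for $\theta$. By Lemma~\ref{lem:cert}(ii), $\zeta$ is also a $k$-certificate for $\varphi$. Put $d=m(n-1)$.

Let $B$ have the $(p,n)$-property, and let $\mu$ be any probability measure on $B$. Among $p$ independent draws from $\mu$ some $n$ are consistent, so the consistent $n$-tuples have measure at least $1/\binom pn$. By Lemma~\ref{lem:helly} there is $e\in B^{n-1}$ with $\mu(\delta(y,e))\geq\eps$.

This holds for every $\mu$. By von Neumann's minimax theorem, there is therefore a probability measure $\nu$ on $B^{n-1}$ such that
\[
\nu(\delta(b,w))\geq\eps\qquad\text{for every }b\in B.
\]
Theorem~\ref{thm:net} now gives $\bar e\in(B^{n-1})^m$ with $\vDash\zeta(b,\bar e)$ for all $b\in B$.
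\end{proof}

A consistent set has the $(n,n)$-property. We obtain the first part of Conjecture~\ref{conj}, with a single formula witnessing non-dividing.

\begin{cor}\label{cor:ulcfs}
There are $d$ and a $k$-certificate $\zeta$ for $\varphi$ such that every finite non-empty consistent set $B$ satisfies $B\subseteq\zeta(\M,\bar e)$ for some $\bar e\in B^d$. In particular, no $\varphi(x,b)$ with $b\in B$ $k$-divides over $\bar e$.
\end{cor}

\begin{rmk}
\begin{enumerate}
\item The same holds for a $\Delta$-type over a finite set, for any finite set $\Delta$ of formulas. Apply the corollary to each formula of $\Delta$ and to its negation, and take the union of the bases. Conjunctions of bounded length can be included in $\Delta$.
\item Combining linear programming duality with $\eps$-nets is the method of Alon and Kleitman \cite{AK92}. Matou\v sek used it for families of finite VC-dimension \cite{Mat04}, and related minimax arguments yield sample compression \cite{MY16} and uniform definability of types \cite{EK21}. In our proof the net is taken for the certificate $\delta$ and not for $\varphi$, and Lemma~\ref{lem:cert}(ii) carries the conclusion back to $\varphi$.
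\end{enumerate}
\end{rmk}

\section{Counting types and local character over infinite sets}\label{sec:app}

\subsection{A Sauer--Shelah lemma}

\begin{dfn}\label{dfn:count}
A \emph{positive $\varphi$-type} over a set $A$ of $y$-tuples is a consistent set $\{\varphi(x,b)\}_{b\in B}$ with $B\subseteq A$. Two such types are \emph{$m$-incompatible} if they have subsets of size at most $m$ whose union is inconsistent. Let $f^m_\varphi(h,l)$ be the largest size of a family of pairwise $m$-incompatible positive $\varphi$-types, each of size at most $h$, over a set of $l$ tuples.
\end{dfn}

Negated instances can be included by passing to the formula $\varphi(x,y)\leftrightarrow z=z'$. The trivial bound on $f^m_\varphi(h,l)$ is $O(l^h)$. The passage from ULCFS to a polynomial bound is due to Chernikov and Jiang \cite{CJ26}; certificates make it short.

\begin{thm}\label{thm:count}
Assume that $T$ is $\NTP$. For all $\varphi$ and $m$ there is $d$ such that for every $h$ there is $C_h$ with $f^m_\varphi(h,l)\leq C_hl^d$ for all $l\geq1$.
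\end{thm}

\begin{proof}
Let $\psi(x;y_0,\dots,y_{2m-1})=\bigwedge_{i<2m}\varphi(x,y_i)$. Apply Corollary~\ref{cor:ulcfs} to $\psi$ with $k=2$, obtaining $d_0$ and $\zeta$. Let $s$ be given by Lemma~\ref{lem:cert} for $\zeta$. Put $d=2md_0$, and let $C_h$ be the Ramsey number for monochromatic sets of size $s$ in colourings of pairs with $h^{2m}$ colours.

Consider a family as in Definition~\ref{dfn:count} with more than $C_hl^d$ members. Its members are non-empty. If $B$ is the parameter set of one of them, then $B^{2m}$ is consistent for $\psi$, so it is contained in $\zeta(\M,\bar e)$ for some $\bar e\in B^d$. There are at most $l^d$ choices of $\bar e$, so some $C_h$ members share the same one.

Enumerate the parameter sets of these members as $h$-tuples $\bar b^i$, for $i<C_h$, allowing repetitions. Colour a pair $i<j$ by some $(\sigma,\tau)\in h^m\times h^m$ such that the subtuples $\bar b^i_\sigma$ and $\bar b^j_\tau$ are jointly inconsistent for $\varphi$. Take a monochromatic set of size $s$, with colour $(\sigma,\tau)$. As $i$ ranges over this set, the formulas $\psi(x;\bar b^i_\sigma\bar b^i_\tau)$ are pairwise inconsistent. But their parameters all satisfy $\zeta(\,\cdot\,,\bar e)$, contradicting Lemma~\ref{lem:cert}(i).
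\end{proof}

\subsection{Local character in pairs}

For $A\subseteq M\vDash T$, the pair $(M,A)$ is the expansion of $M$ by a predicate for $A$. The next statement is modelled on the honest definitions of Chernikov and Simon \cite{CS13}.

\begin{thm}\label{thm:pair}
Assume that $T$ is $\NTP$. Let $A\subseteq M\vDash T$ and let $c$ be a finite tuple from $M$. There are $(M',A')\succeq(M,A)$ and $C\subseteq A'$ with $|C|\leq|T|$ such that $\tp(c/A')$ does not divide over $C$.
\end{thm}

\begin{proof}
We build an elementary chain $(M_i,A_i)_{i<\omega}$ starting with $(M,A)$. Suppose that $(M_i,A_i)$ is given. For each $\varphi(x,y)$ with an instance in $\tp(c/A_i)$, and each $k$, let $\zeta$ be as in Corollary~\ref{cor:ulcfs}. Consider the conditions on $\bar w$ saying that it lies in the predicate and that $\zeta(b,\bar w)$ holds whenever $\varphi(x,b)\in\tp(c/A_i)$. By the corollary they are finitely satisfiable in $(M_i,A_i)$.

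Realize these conditions, for all $\varphi$ and $k$, in an elementary extension $(M_{i+1},A_{i+1})$. Let $C_i\subseteq A_{i+1}$ consist of the coordinates of the chosen realizations. Then $|C_i|\leq|T|$, and no formula in $\tp(c/A_i)$ divides over $C_i$. Take $(M',A')$ to be the union of the chain and $C=\bigcup_iC_i$.
\end{proof}

We can now finish the proof of the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Item (i) implies the others by Corollary~\ref{cor:ulcfs} and Theorems~\ref{thm:count}, \ref{thm:pair} and~\ref{thm:res}. Suppose that $T$ has $\TP$. Then (v) fails by \cite[Proposition 4.11]{BC14}. By Fact~\ref{fct:basic}(iii) and compactness, there are $\varphi$ and a strongly indiscernible array $(a_{tj})_{t<|T|^+,\,j<\omega}$ with $2$-inconsistent rows and consistent paths. Each $\varphi(x,a_{t0})$ $2$-divides over the union of the other rows.

For any $d$, the set $B=\{a_{t0}:t\leq d\}$ refutes (ii). The paths through $h$ rows and $\lfloor l/h\rfloor$ columns show that $f^1_\varphi(h,l)\geq\lfloor l/h\rfloor^h$, which refutes (iii).

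For (iv), let $A$ be the set of all coordinates of the array, let $c$ realize $\{\varphi(x,a_{t0})\}_t$, and let $M$ be a model containing $Ac$. Suppose that $(M',A')$ and $C$ are as in (iv). For each $t$ there are a $2$-certificate $\delta_t$ and a tuple $e_t$ from $C$ with $\vDash\delta_t(a_{t0},e_t)$. Infinitely many $t$ share the same pair $(\delta,e)$. Let $r$ be the length of $e$, and let $F$ be a set of $r+1$ such indices. By elementarity there is an $r$-tuple $e'$ from $A$ with $\vDash\delta(a_{t0},e')$ for all $t\in F$. But $e'$ lies in the union of $r$ rows, so $\varphi(x,a_{t0})$ $2$-divides over $e'$ for some $t\in F$. This is a contradiction.
\end{proof}

\subsection{Singular cardinals}

Kaplan and Simon \cite{KS17} proved that in an NIP theory a type over a model of singular size, with cofinality above $|T|$, is finitely satisfiable in a smaller submodel. They asked whether the version with non-forking holds in $\NTP$ theories. It does, and Lemma~\ref{lem:indep} is enough for this.

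\begin{prp}
Assume that $T$ is $\NTP$. Let $p$ be a complete type in finitely many variables over $A$, where $|A|=\kappa$ is singular and $\cf\kappa>|T|$. Then $p$ does not divide over some subset of $A$ of size less than $\kappa$. If $A$ is a model, then $p$ does not fork over some elementary submodel of size less than $\kappa$.
\end{prp}

\begin{proof}
Since $\cf\kappa>|T|$, it suffices to find, for fixed $\varphi$ and $k$, a subset of size less than $\kappa$ over which no instance of $\varphi$ in $p$ $k$-divides. Suppose that there is none. Let $n$ be as in Lemma~\ref{lem:indep}, and write $A$ as an increasing union $\bigcup_{i<\cf\kappa}A_i$ with $|A_i|<\kappa$.

For $t=0,\dots,n-1$ in turn, and for all $i<\cf\kappa$, choose $\varphi(x,b^t_i)\in p$ which $k$-divides over $A_i\cup\{b^{t'}_{i'}:t'<t,\ i'<\cf\kappa\}$. Then choose $i_{n-1},\dots,i_0$ in this order, so that $A_{i_t}$ contains $b^{t'}_{i_{t'}}$ for all $t'>t$. The $n$ formulas $\varphi(x,b^t_{i_t})$ are jointly consistent, and each $k$-divides over the parameters of the others. This contradicts Lemma~\ref{lem:indep}.

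If $A$ is a model, enlarge the subset to an elementary submodel of size less than $\kappa$, and use that forking equals dividing over models \cite{CK12}.
\end{proof}

The bounds above come from compactness and use $\NTP$ for formulas other than $\varphi$. Two quantitative problems remain.

\begin{qst}
\begin{enumerate}
\item If $x=x$ has finite burden, can the exponent $d$ in Theorem~\ref{thm:count} be bounded in terms of that burden alone?
\item For $m=1$, can one take $C_h=2^{O(h)}$? The random graph shows that $C_h$ must grow at least exponentially.
\end{enumerate}
\end{qst}

\end{document}
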